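\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{asm}{Assumption}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Bx}{\mathcal{B}}
\newcommand{\Lw}{\mathcal{L}}
\newcommand{\Rt}{\mathcal{R}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Hs}{\mathsf{H}}
\newcommand{\jf}{\mathbf{j}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\eps}{\varepsilon}
\title{Blowup for defocusing supercritical wave equations in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the defocusing wave equation $\Box u+|u|^{p-1}u=0$ for $\R^m$-valued functions in three spatial dimensions. We prove that there is an $m$ such that, for every sufficiently large odd $p$, this equation has a nontrivial discretely self-similar solution which is smooth in the closed backward lightcone of its singularity. As a consequence, smooth and compactly supported data can blow up in finite time, although the energy is positive. The blowup persists under strong perturbations of the equation and is stable up to finite codimension, without symmetry assumptions.
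\end{abstract}

\section{Introduction}
Much of what is known about singularities of nonlinear waves was found in the focusing model $\Box u=|u|^{p-1}u$, where $\Box=\partial_t^2-\Delta$. This model inherits its blowup from the ordinary differential equation $\ddot u=|u|^{p-1}u$. Donninger and Wallauch \cite{DW20} asked how far such a phenomenon carries over to more realistic equations. They showed that, in three dimensions and for all $p>3$, it is unaffected by a large class of lower order terms. There is, however, one feature of the model that most field theories do not share: its potential energy is negative. Once the sign is reversed, all solutions of the ODE are periodic. The basic question in the supercritical regime is whether singularities can still form.

In this paper we answer this question affirmatively, in three spatial dimensions, for the standard $O(m)$-invariant equation
\begin{equation}\label{eq:main}
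\Box u+|u|^{p-1}u=0,\qquad u(t,x)\in\R^m,\quad x\in\R^3,
\end{equation}
provided that $m$ and $p$ are large. We also show that the resulting blowup is as insensitive to lower order terms as the ODE blowup.

The mechanism is best seen in the limit $p\to\infty$. The nonlinearity is then negligible where $|u|<1$ and enormous where $|u|>1$, so it acts like a rigid wall. If a free wave grazes the wall along an incoming lightcone, the reflection launches an incoming front across which the gradient of $u$ jumps. We call such a front a \emph{kink}. Its thickness is about $1/p$ times the radius at which it was created. In three dimensions a kink that focuses at the origin produces an amplitude of order one, so it may reach the wall again on a much smaller scale. We let two consecutive kinks cooperate. The older one focuses and lifts the solution to the wall, while the younger one supplies the velocity of the impact. A head-on reflection would then create a third kink that is twice as strong as the second. By using two angular momenta we make the impact oblique and reduce this factor to exactly one. The process then repeats forever, on scales that shrink by a factor of order $p^{-1/2}$ in each step.

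\subsection{Setup}
Throughout, $p$ is an odd integer and $a:=\frac{2}{p-1}$. Eq.~\eqref{eq:main} conserves the positive energy
\[
\int_{\R^3}\Big(\tfrac12|\partial_tu|^2+\tfrac12|\nabla u|^2+\tfrac1{p+1}|u|^{p+1}\Big)dx
\]
and is invariant under $u\mapsto\lambda^au(\lambda\,\cdot)$. It is supercritical for $p>5$. We work in the backward lightcone
\[
\Gamma:=\{(t,x)\in\R^{1+3}:t<0,\ |x|\le|t|\},
\]
and smoothness on $\Gamma$ always includes the lateral boundary. Our main result reads as follows.

\begin{thm}\label{thm:main}
There exist $m,p_0\in\mathbb N$ and a linear isometry $\E$ of $\R^m$ with $\E^2=1$ such that the following holds. For every odd $p\geq p_0$ there are a $\lambda\in(0,1)$, $\lambda\simeq p^{-1/2}$, and a solution $u_*\in C^\infty(\Gamma,\R^m)$ of Eq.~\eqref{eq:main}, not identically zero, that satisfies
\begin{equation}\label{eq:dss}
u_*(t,x)=\lambda^a\,\E\,u_*(\lambda t,\lambda x),\qquad (t,x)\in\Gamma.
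\end{equation}
In particular, there are initial data in $C_c^\infty(\R^3,\R^m)^2$ for which Eq.~\eqref{eq:main} has no global smooth solution.
\end{thm}

Next, we allow for perturbations in the spirit of \cite{DW20}, i.e., we consider
\begin{equation}\label{eq:pert}
\Box u+|u|^{p-1}u+F(t,x,u,\partial u)=0.
\end{equation}

\begin{asm}\label{asm:F}
We have $F=A(t,x,u)+\sum_{i=0}^3B^i(t,x,u)\partial_iu$. Here the vector $A$ and the matrices $B^i$ are polynomials in $u$, of degree less than $p$ and less than $\frac{p-1}2$, respectively, and their coefficients are smooth near $(t,x)=(0,0)$.
\end{asm}

No smallness, sign condition, or symmetry is required. Mass terms, damping terms, and all polynomial potentials with leading part $\frac{1}{p+1}|u|^{p+1}$ are covered. We write $u[t]:=(u(t,\cdot),\partial_tu(t,\cdot))$ and $\mathcal H:=H^2\times H^1(\B^3_1)$, and for $\mathbf v=(v_0,v_1)$ we set $\mathbf v^T:=(T^{-a}v_0(\cdot/T),T^{-a-1}v_1(\cdot/T))$.

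\begin{thm}\label{thm:pert}
Let $m,p,\lambda,u_*$ be as in Theorem \ref{thm:main} and suppose that Assumption \ref{asm:F} holds. Then there exist $C,\eps,\omega>0$ and a finite-dimensional space $\mathcal Z$ of smooth pairs on $\overline{\B_1^3}$ with the following property. Let $T=\lambda^n$ with $n$ even and sufficiently large, and let $\mathbf v$ be a smooth pair on $\overline{\B_1^3}$ with $\|\mathbf v\|_{\mathcal H}\le\eps$. Then there is a $\mathbf z\in\mathcal Z$ such that Eq.~\eqref{eq:pert} has a smooth solution $u$ on $\Gamma\cap\{t\geq-T\}$ with $u[-T]=u_*[-T]+(\mathbf v+\mathbf z)^T$ and
\[
|t|^{a+j-\frac32}\|u(t,\cdot)-u_*(t,\cdot)\|_{\dot H^j(\B^3_{|t|})}\le C(|t|/T)^\omega
\]
for $j\in\{0,1,2\}$ and all $t\in[-T,0)$. In particular, $u$ is unbounded as $t\to0-$.
\end{thm}

The numbers $m$ and $p_0$ come from asymptotic arguments, and we do not compute them. Our proof does not cover real or complex scalar fields, i.e., $m=1,2$.

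\subsection{Related results}
For the focusing equation we refer to \cite{MZ03,DS16,DW20} and the references therein. For the scalar defocusing equation in three dimensions, global regularity goes back to J\"orgens \cite{Jor61} if $p<5$, and to Struwe \cite{Str88} and Grillakis \cite{Gri90} if $p=5$. Tao \cite{Tao07} reached a logarithmically supercritical nonlinearity for radial data. For $p>5$, Kenig and Merle \cite{KM11} and Killip and Visan \cite{KV11} showed that blowup is impossible as long as the critical Sobolev norm stays bounded, while Lebeau \cite{Leb05} proved loss of regularity for data below the critical index.

The result closest to ours is due to Tao \cite{Tao16}. He constructed a discretely self-similar solution to a defocusing system with $40$ components in three dimensions. There the potential is not given in advance. It is built to fit the solution by means of the Nash embedding theorem, so the method does not apply to Eq.~\eqref{eq:main}. For the pure power, Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS22} derived blowup for the Schr\"odinger equation from imploding compressible flows. Shao, Wei, and Zhang \cite{SWZ25} and Buckmaster and Chen \cite{BC24} carried this approach over to complex-valued waves in dimensions $d\geq4$. The real-valued equation is the subject of the recent preprint \cite{SWZ26}, and large odd powers are used for the Schr\"odinger equation in twelve dimensions in \cite{OAI26}. We are not aware of an earlier blowup result for Eq.~\eqref{eq:main} in three dimensions, for any $m$.

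Our construction does not involve a fluid. The picture of a wave that is reflected by a rigid obstacle is classical for the vibrating string \cite{AP75,Sch80}, and we resolve the reflection by Liouville's explicit formula \cite{Lio53}. The treatment of lower order terms follows the scaling argument of \cite{DW20}.

\subsection{Preliminary transformations}
For $\ell\geq1$ let $Y_\ell:\mathbb S^2\to\R^{2\ell+1}$ consist of an orthonormal basis of real spherical harmonics of degree $\ell$, multiplied by a constant so that $|Y_\ell|\equiv1$. The degrees $\ell_1,\ell_2$ will be fixed in Proposition \ref{prop:match}, and $m:=2\ell_1+2\ell_2+2$. We call
\[
u(t,x)=\big(f_1(t,r)Y_{\ell_1}(x/r),\ f_2(t,r)Y_{\ell_2}(x/r)\big),\qquad r=|x|,
\]
\emph{equivariant} and identify it with $(f_1,f_2)\in\R^2$. This identification preserves $|u|$, and continuous equivariant maps vanish on the axis $r=0$. We set $\E(f_1,f_2):=(f_1,-f_2)$.

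We use the null coordinates
\[
\xi=t+r,\qquad\eta=t-r,
\]
so that $\Gamma$ corresponds to $\xi\le0$. In Sections 2 and 3, $\partial$ stands for $\partial_\xi$ or $\partial_\eta$ acting on $(f_1,f_2)$. The norm $\|\cdot\|_\Lip$ is the sum of the supremum and the Lipschitz constant. For equivariant maps it refers to $u$ as a function of $(t,x)$.

Finally, it suffices to solve
\begin{equation}\label{eq:gamma}
\Box u+\gamma|u|^{p-1}u=0
\end{equation}
for some constant $\gamma>0$, since then $\gamma^{1/(p-1)}u$ solves Eq.~\eqref{eq:main}. We will use $\gamma$ to put the wall at the right height.

\section{Linear theory}
Away from thin layers our solution will be a free wave. In this section we find the free wave that is able to reproduce itself.

\subsection{The retarded solution}
Let $\Rt G$ be the solution of $\Box u=G$ that vanishes in the past. Its values on $\Gamma$ depend only on the values of $G$ on $\Gamma$. We denote the Legendre polynomials by $P_\ell$.

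\begin{lem}\label{lem:ret}
Let $G$ be bounded, equivariant, and supported in $|t|\le p^{1/3}$. Then, on $\Gamma$,
\begin{equation}\label{eq:ret}
(\Rt G)_i=\frac1{4r}\iint_{\eta'\le\eta\le\xi'\le\xi}P_{\ell_i}(\mu)\,r'G_i\,d\xi'd\eta',\qquad
\mu=1-\frac{(\xi-\xi')(\eta-\eta')}{2rr'}\in[-1,1].
\end{equation}
With double integrals over the same region, $v:=r\Rt G$ satisfies
\begin{equation}\label{eq:retder}
\begin{split}
\Big|\partial_\xi v-\frac14\int^\eta r'G(\xi,\eta')d\eta'\Big|&\lesssim\frac1r\iint r'|G|,\\
|\partial_\eta v|&\lesssim\int_\eta^\xi r'|G(\xi',\eta)|d\xi'+\int^\eta r'|G(\eta,\eta')|d\eta'+\frac1r\iint(r+r')|G|.
\end{split}
\end{equation}
Furthermore,
\begin{equation}\label{eq:crude}
|\Rt G|+r|\partial\Rt G|\lesssim p\sup|G|.
\end{equation}
If $G$ is the restriction of a Lipschitz map $G_0$ to a time slab, then $\|\Rt G\|_\Lip\lesssim p\|G_0\|_\Lip$.
\end{lem}
\begin{proof}
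Insert the Funk--Hecke formula into Kirchhoff's formula and trade the cosine $\mu$ of the angle between $x$ and $x'$ for $t'=t-|x-x'|$. This gives \eqref{eq:ret}. In the region of integration we have $|\partial_\xi\mu|\le\frac1r$ and $|\partial_\eta\mu|\le\frac1r+\frac1{r'}$, so \eqref{eq:retder} follows by differentiation. The variable $\xi'$ runs through an interval of length $2r$, and all other lengths are $O(p^{1/3})$. This yields \eqref{eq:crude}. For the last claim, extend $G_0$ to a Lipschitz map and differentiate Kirchhoff's formula.
\end{proof}

For a bounded \emph{profile} $h:(-\infty,0]\to\R^2$ we define the equivariant free wave $\Lw h$ on $\Gamma$ by
\begin{equation}\label{eq:L}
(\Lw h)_i:=\frac12\int_{-1}^1P_{\ell_i}(\mu)h_i(t+r\mu)\,d\mu=\frac1{2r}\int_\eta^\xi P_{\ell_i}\Big(1-\frac{\xi-\xi'}r\Big)h_i(\xi')\,d\xi'.
\end{equation}
Clearly $|\Lw h|\lesssim\sup|h|$. On compact sets away from the axis, $\partial\Lw h$ is bounded in terms of $\sup|h|$, and $\partial^2\Lw h$ is bounded in terms of $\|h\|_\Lip$.

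\subsection{Kinks with large angular momentum}
A kink is a profile of the form $h(s)=\jf\,\Hs(\theta+s)$, where $\jf\in\R^2$ and
\[
\Hs(s):=\frac1{1+e^{-s}}.
\]
For such a profile we have $(\Lw h)_i=\jf_i\Phi_{\ell_i}(\theta+\xi,r)$ with
\[
\Phi_\ell(\theta,r):=\frac1{2r}\int_0^{2r}P_\ell(1-y/r)\,\Hs(\theta-y)\,dy.
\]
We compare $\Phi_\ell$ to
\[
\Psi(\theta,\zeta):=\zeta\int_0^\infty J_0(2\sqrt{y\zeta})\,\Hs(\theta-y)\,dy,\qquad\zeta>0.
\]
All facts on Legendre and Bessel functions that we use can be found in \cite{NIST}.

\begin{lem}\label{lem:ell}
As $\ell\to\infty$, we have $\ell^2\Phi_\ell(\theta,\frac{\ell^2}{2\zeta})\to\Psi(\theta,\zeta)$ in $C^\infty_{\mathrm{loc}}(\R\times(0,\infty))$. Furthermore, uniformly in $\ell\geq1$,
\begin{equation}\label{eq:tail}
\ell^2\big|\Phi_\ell(\theta,\tfrac{\ell^2}{2\zeta})\big|\lesssim e^\theta\min\{\zeta,\zeta^{-1/4}\}.
\end{equation}
\end{lem}
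\begin{proof}
We have
\[
P_\ell(1-2y/\ell^2)=\sum_{n=0}^\ell\frac{(\ell+n)!}{(\ell-n)!\,\ell^{2n}}\frac{(-y)^n}{n!^2},
\]
and the first fraction is at most $2^n$ and tends to $1$. Hence these polynomials converge to $J_0(2\sqrt y)$ with all derivatives, and each derivative is bounded by $Ce^{C\sqrt y}$. Since $\Hs(\theta-y)$ and its derivatives are $O(e^{\theta-y})$, the first claim follows by dominated convergence.

The bound by $e^\theta\zeta$ is a consequence of $|P_\ell|\le1$. For the other one, Legendre's equation and two integrations by parts give
\[
\ell(\ell+1)|\Phi_\ell|=\frac12\Big|\int_0^{2r}P_\ell(1-\tfrac yr)\,\partial_y\big[y(2-\tfrac yr)\partial_y\Hs(\theta-y)\big]dy\Big|\lesssim e^\theta\int_0^{2r}|P_\ell(1-\tfrac yr)|(1+y)e^{-y}dy.
\]
For $r=\frac{\ell^2}{2\zeta}$, Bernstein's inequality $|P_\ell(\cos\vartheta)|\le(\ell\sin\vartheta)^{-1/2}$ implies
\[
|P_\ell(1-\tfrac yr)|\le(\zeta\min\{y,2r-y\})^{-1/4},
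\]
and \eqref{eq:tail} follows.
\end{proof}

For large $\theta$ the function $\Psi$ oscillates. We describe it in the variables
\[
z=2\sqrt{\theta\zeta},\qquad k=\sqrt{\zeta/\theta}.
\]

\begin{lem}\label{lem:wkb}
With $\theta_+:=\max\{\theta,1\}$ we have
\begin{equation}\label{eq:Psibound}
|\Psi(\theta,\zeta)|^2\lesssim\theta_+\min\big\{(\zeta/\theta_+)^{1/2},(\theta_+/\zeta)^{1/2}\big\}.
\end{equation}
For $\theta\geq1$ there is a smooth complex function $b$ such that
\[
\Psi=\sqrt{\theta/\pi}\ \mathrm{Re}\big(e^{i(z-\frac{3\pi}4)}b(k,\theta)\big),\qquad
\partial_k^n(\theta\partial_\theta)^j\big(b(k,\theta)-b_0(k)\big)=O(\theta^{-1})
\]
for all $n,j\geq0$, locally uniformly in $k>0$. Here $b_0(k):=\sqrt k\,\frac{\pi k}{\sinh\pi k}$.
\end{lem}
\begin{proof}
Integration by parts yields
\[
\Psi=\int_0^\infty\sqrt{y\zeta}\,J_1(2\sqrt{y\zeta})\,\Hs'(\theta-y)\,dy=\int_0^\infty yJ_2(2\sqrt{y\zeta})\,\Hs''(\theta-y)\,dy.
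\]
Since $|J_n(x)|\lesssim x^{-1/2}$ and $|\Hs'(s)|+|\Hs''(s)|\lesssim e^{-|s|}$, we obtain \eqref{eq:Psibound}.

Define $b$ by replacing $J_1$ with the Hankel function $H^{(1)}_1$ in the first integral, and substitute $y=\theta-s$. The region $|s|\geq\theta/2$ contributes an exponentially small amount. For $|s|\le\theta/2$ we have $2\sqrt{y\zeta}=z-ks+O(s^2/\theta)$, and Hankel's expansion gives
\[
\sqrt{y\zeta}\,H_1^{(1)}(2\sqrt{y\zeta})=\sqrt{k\theta/\pi}\ e^{i(z-\frac{3\pi}4)}e^{-iks}\big(1+O(\tfrac{1+s^2}\theta)\big).
\]
Applying $\partial_k$ or $\theta\partial_\theta$ to the error only produces further powers of $s$. The claim now follows from $\int_\R e^{-iks}\Hs'(s)ds=\frac{\pi k}{\sinh\pi k}$.
\end{proof}

We note that
\[
g(k):=\frac{kb_0'(k)}{b_0(k)}=\frac32-\pi k\coth\pi k
\]
satisfies $g'<0$ and has exactly one zero $k_*>0$. Thus $k_*$ is the only maximum point of $b_0$.

\subsection{The matching conditions}
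We abbreviate $\Phi^i:=\Phi_{\ell_i}$ and $S_w:=(1-w)(\Phi^1)^2+w(\Phi^2)^2$. The following system for $(\theta,r,w)$ will turn out to say that a kink reproduces itself:
\begin{equation}\label{eq:match}
\begin{cases}
\Phi^1=\Phi^2,\\
(1-w)\partial_r\Phi^1+w\partial_r\Phi^2=0,\\
2(2w-1)\Hs(\theta)-4r\big[(1-w)\partial_\theta\Phi^1+w\partial_\theta\Phi^2\big]=1.
\end{cases}
\end{equation}

\begin{prop}\label{prop:match}
There exist $\ell_1,\ell_2\geq1$ and a solution $(\bar\theta,\bar r,\bar w)$ of \eqref{eq:match} with the following properties.
\begin{enumerate}
\item The Jacobian of \eqref{eq:match} is invertible at this solution, $\bar w\in(\frac12,1)$, and $\Phi^1(\bar\theta,\bar r)<0$.
\item On $\{\theta\le\bar\theta,\ r>0\}$ the function $S_{\bar w}$ attains its supremum at $(\bar\theta,\bar r)$ and nowhere else. At this point, $\partial_r^2S_{\bar w}<0<\partial_\theta S_{\bar w}$.
\end{enumerate}
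\end{prop}
\begin{proof}
We first prove the analogous statement for
\[
\Psi^1(\theta,\zeta):=\Psi(\theta,\zeta),\qquad\Psi^2(\theta,\zeta):=\alpha^{-2}\Psi(\theta,\alpha^2\zeta)
\]
with a suitable $\alpha>1$. In this version $\partial_r$ is replaced by $\partial_\zeta$ and the factor $4r$ by $2/\zeta$, and we put $S:=(1-w)(\Psi^1)^2+w(\Psi^2)^2$.

\emph{Step 1: The equations.} Let $N$ be a large integer, $Z:=2\pi N-\frac\pi4$, and $\epsilon:=Z^{-1/2}$. We look for a point $(\theta_0,\zeta_0)$ with coordinates $k=k_0$ and $z=z_0$, and we set
\[
z_0=Z+\epsilon s,\qquad\alpha=1+\epsilon^2(2\pi+\epsilon d).
\]
The unknowns are $(k_0,s,w,d)$. All error terms below are locally uniform in these variables, together with their derivatives. We have $\theta_0=\frac{z_0}{2k_0}\simeq\epsilon^{-2}$ and $\alpha z_0=Z+2\pi+\epsilon(s+d)+O(\epsilon^3)$. By Lemma \ref{lem:wkb}, at $(\theta_0,\zeta_0)$,
\begin{align*}
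\Psi^1&=-\sqrt{\theta_0/\pi}\,|b(k_0,\theta_0)|\cos\big(\epsilon s+O(\epsilon^2)\big),\\
\Psi^2&=-\sqrt{\theta_0/\pi}\,\alpha^{-2}|b(\alpha k_0,\theta_0)|\cos\big(\epsilon(s+d)+O(\epsilon^2)\big).
\end{align*}
In particular, both are negative. Their $z$-derivatives at fixed $\theta$ equal $\sqrt{\theta_0/\pi}\,b_0(k_0)$ times $\epsilon s+O(\epsilon^2)$ and $\epsilon(s+d)+O(\epsilon^2)$, respectively. Moreover, $\zeta^{-1}\partial_\theta\Psi^i=O(\epsilon)$. We write the first equation as $\epsilon^{-2}\log(\Psi^2/\Psi^1)=0$ and divide the second by its leading factor. As $N\to\infty$, the three equations then converge in $C^1_{\mathrm{loc}}$ to
\begin{equation}\label{eq:lim3}
-sd-\tfrac12d^2-2\pi(2-g(k_0))=0,\qquad s+wd=0,\qquad4w-3=0.
\end{equation}

We add a fourth equation. Put
\[
\Sigma:=(1-w)b(k,\theta)^2+w\alpha^{-4}e^{2i(\alpha-1)z}b(\alpha k,\theta)^2,\qquad D:=\frac\theta{2\pi}|\Sigma|,\qquad\varphi:=2z-\frac{3\pi}2+\arg\Sigma.
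\]
For $w$ near $\frac34$, large $\theta$, and $k$ in a compact set, $\Sigma$ does not vanish, and
\begin{equation}\label{eq:env}
S=E-D(1-\cos\varphi),\qquad E:=D+\frac\theta{2\pi}\big[(1-w)|b(k,\theta)|^2+w\alpha^{-4}|b(\alpha k,\theta)|^2\big].
\end{equation}
In the variables $X=\theta/\theta_0$ and $Y=z/z_0$ we have $k=k_0Y/X$. Hence
\begin{equation}\label{eq:Elim}
\frac E{\theta_0}\to\frac X{2\pi}\,b_0(k_0Y/X)^2\big(1+|1-w+we^{4\pi iY}|\big)
\end{equation}
in $C^\infty_{\mathrm{loc}}$, jointly with the unknowns. The fourth equation is $\partial_Y\log E=0$ at $X=Y=1$. It converges to $2g(k_0)=0$.

The limiting system has the solution
\[
k_0=k_*,\qquad w=\tfrac34,\qquad d=4\sqrt\pi,\qquad s=-3\sqrt\pi.
\]
Its Jacobian is invertible, because $g'(k_*)\neq0$ and the first two equations of \eqref{eq:lim3} have determinant $d/2$ with respect to $(s,d)$. So for large $N$ the four equations have a solution close to this one. For fixed $d$, the Jacobian of \eqref{eq:lim3} with respect to $(k_0,s,w)$ is triangular and invertible as well. This proves the analogue of (1).

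\emph{Step 2: The maximum.} At $(\theta_0,\zeta_0)$ the first two equations give $\partial_zS=0$, and the fourth gives $\partial_zE=0$. By \eqref{eq:env},
\[
\sin\varphi\,\big(D\,\partial_z\varphi+\partial_zD\,\tan\tfrac\varphi2\big)=0
\]
there. Since $\varphi\in2\pi\mathbb Z+O(\epsilon)$, $\partial_z\varphi=2+O(\epsilon^2)$, and $\partial_zD=O(\epsilon^2)D$, we infer $\varphi\in2\pi\mathbb Z$. Consequently, at this point,
\[
S=E,\qquad\partial_\theta S=\partial_\theta E,\qquad\partial_z^2S\le\partial_z^2E.
\]
For $k_0=k_*$ and $w=\frac34$, the limit in \eqref{eq:Elim} attains its maximum over $X\le1$ only at $X=Y=1$. There its $X$-derivative is positive and its second $Y$-derivative is negative. As $\partial_YE$ vanishes exactly at $(1,1)$, the same holds for $E$ on the set
\[
\{c_1\le X\le1,\ c_1\le k\le c_1^{-1}\},
\]
for any fixed small $c_1>0$ and large $N$. On this set $S\le E$. On the rest of $\{\theta\le\theta_0\}$ we have $S\lesssim c_1\theta_0$ by \eqref{eq:Psibound}. This proves the analogue of (2), and we now fix $N$.

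\emph{Step 3: Finite angular momenta.} Let $\ell_1\to\infty$, $\ell_2=\lfloor\alpha\ell_1\rfloor$, and $r=\frac{\ell_1^2}{2\zeta}$. By Lemma \ref{lem:ell}, $\ell_1^2\Phi^i\to\Psi^i$ in $C^\infty_{\mathrm{loc}}$. Therefore the nondegenerate solution persists, which gives (1). In a fixed small rectangle around $(\theta_0,\zeta_0)$ the function $S_{\bar w}$ is strictly increasing in $\theta$ and strictly concave in $\zeta$, and $\partial_\zeta S_{\bar w}$ vanishes at the solution. Outside of the rectangle, and for $\theta\le\bar\theta$, it is smaller than at the solution. This follows from Step 2, the locally uniform convergence, and \eqref{eq:tail}. Hence (2) holds.
\end{proof}

From now on $\ell_1$ and $\ell_2$ are fixed. We set
\[
\jf(w):=S_{\bar w}(\bar\theta,\bar r)^{-1/2}(\sqrt{1-w},\sqrt w),\qquad h_{\theta,w}(s):=\jf(w)\Hs(\theta+s),\qquad\bar h:=h_{\bar\theta,\bar w}.
\]
Then $|\Lw\bar h|$ has the maximum $1$ on $\Gamma$. It is attained only at the point $(\xi,\eta)=(0,-2\bar r)$, and by \eqref{eq:tail} the supremum outside of any neighborhood of this point is less than $1$. At this point both components of $\Lw\bar h$ are negative, $\Lw\bar h\cdot\partial_\xi\Lw\bar h>0$, and $\Lw\bar h\cdot\E\jf(\bar w)>0$. The last inequality uses $\bar w>\frac12$.

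We may therefore fix a small $\delta\in(0,\bar r/4)$, the box
\[
\Bx:=\{-\delta\le\xi\le0,\ \eta\in I\},\qquad I:=[-2\bar r-\delta,-2\bar r+\delta],
\]
a subinterval $I'\subset I$, and small constants $c,\nu,\eps_0>0$ such that the following holds whenever $\|h-\bar h\|_\Lip\le\eps_0$.
\begin{enumerate}
\item[(H1)] We have $|\Lw h|\le1-4c$ on $\Gamma\setminus\Bx$ and $|\Lw h|\geq1-\frac c2$ on $\{0\}\times I'$.
\item[(H2)] On $\Bx$ both components of $\Lw h$ are at most $-c$. If both points in \eqref{eq:ret} belong to $\Bx$, then $P_{\ell_i}(\mu)>0$.
\item[(H3)] On $\Bx$ we have $\Lw h\cdot\big(\partial_\xi\Lw h+\frac1{2r}\E h(s)\big)\geq3\nu|\Lw h|^2$ for all $s\le0$.
\item[(H4)] On $\{\xi=0\}$ the function $|\Lw h|$ has exactly one maximum point, and it lies in $I'$. We denote its radius by $r_h$.
\end{enumerate}
For (H4) note that $|\Lw h|^2$ is close to $|\Lw\bar h|^2$ in $C^{1,1}(\Bx)$, and hence strictly concave along $\{0\}\times I$. Evaluating at the point from (H4), we define
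\begin{equation}\label{eq:sigma}
\ff(h):=\Lw h,\qquad\sigma(h):=\frac{\Lw h\cdot\big(\partial_\xi\Lw h+\frac1{2r_h}\E h(0)\big)}{|\Lw h|^2},\qquad\tilde\jf(h):=-4r_h\sigma(h)\ff(h).
\end{equation}
Since the maximum point is unique, these quantities are continuous with respect to uniform convergence of $h$. We put $\bar\beta:=1/\sigma(\bar h)$. By decreasing $\eps_0$ and $\nu$ we may assume that $1/\sigma(h)\in[\bar\beta/2,2\bar\beta]$ and $\nu\le1/(2\bar\beta)$.

\begin{lem}\label{lem:Q}
The map $\mathbf Q(\theta,w):=\tilde\jf(h_{\theta,w})-\jf(w)$ is smooth near $(\bar\theta,\bar w)$. It vanishes at this point, and its derivative $\mathbf Q'$ there is invertible.
\end{lem}
\begin{proof}
The radius $r=r_h$ is determined by $\partial_rS_w=0$, and $\partial_r^2S_w\neq0$. By definition,
\[
\mathbf Q_i=-(1+\Lambda\Phi^i)\jf_i(w),\qquad\Lambda:=\frac{2r\partial_\theta S_w+2\Hs(\theta)\big[(1-w)\Phi^1-w\Phi^2\big]}{S_w}.
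\]
So it suffices to show that $(\bar\theta,\bar r,\bar w)$ is a nondegenerate solution of the system $\partial_rS_w=1+\Lambda\Phi^1=1+\Lambda\Phi^2=0$. The difference of the last two expressions is $\Lambda(\Phi^1-\Phi^2)$. Up to multiples of $\Phi^1-\Phi^2$, the function $\partial_rS_w$ is $2\Phi^1$ times the left-hand side of the second equation in \eqref{eq:match}, and $-\Lambda\Phi^1$ is the left-hand side of the third. The claim follows from Proposition \ref{prop:match}.
\end{proof}

\subsection{The incoming field}
The unknown in our construction is the nonlinear term $G$ during one period of the self-similarity. We now compute the wave that all earlier periods send into the present one. Let
\[
\D:=\Gamma\cap\{p^{-1/3}\le|t|\le p^{1/3}\},
\]
and fix a smooth $\chi:\R\to[0,1]$ with $\chi(\xi)=1$ for $\xi\geq-\delta/2$ and $\chi(\xi)=0$ for $\xi\le-\delta$. For an equivariant $G$ on $\D$ we set
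\[
G^\sharp:=\chi(\xi)1_I(\eta)G,\qquad q[G](\xi):=-\frac12\int_IrG^\sharp(\xi,\eta)\,d\eta,\quad\xi\le0.
\]
The constant $M\geq1$ in the next definition will be chosen in Section 4.

\begin{defi}
A pair $(G,\beta)$ with $\beta\in[\bar\beta/2,2\bar\beta]$ is called \emph{admissible} if
\[
\|G\|_\Lip\le2p^3,\qquad|G-G^\sharp|\le2p^{-10},\qquad\int_I|G^\sharp(\xi,\eta)|d\eta\le2Me^{\nu p\xi},
\]
and the profile $h(s):=q[G](\beta s/p)$ satisfies $\|h-\bar h\|_\Lip\le\eps_0$.
\end{defi}

Given an admissible pair, we put
\[
\lambda:=\sqrt{\beta/p},\qquad\D_\lambda:=\Gamma\cap\{\lambda^{1/2}\le|t|\le\lambda^{-1/2}\}.
\]
For large $p$ we have $\Bx\subset\D_\lambda\subset\D$. We further define
\begin{equation}\label{eq:W}
W:=-\Rt(1_{\D_\lambda}G),\qquad W_n(t,x):=\lambda^{na}\E^nW(\lambda^nt,\lambda^nx),\qquad\phi:=\sum_{n\geq1}W_n.
\end{equation}
By Lemma \ref{lem:ret}, $W$ has Lipschitz constant $O(p^4)$, and $W$ vanishes on the axis. So the series converges and $\|\phi\|_{\Lip(\D)}\lesssim p^4$. The next result shows that only two earlier periods matter.

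\begin{lem}\label{lem:in}
For admissible $(G,\beta)$ and large $p$ we have $\phi=\Lw h+O(p^{-1/6})$ on $\D$. On $\Bx$ we also have
\[
\partial_\xi\phi=\partial_\xi\Lw h+\frac{\E h(\xi/\lambda)}{2r}+O(p^{-1/6}),\qquad\partial_\eta\phi=\partial_\eta\Lw h+O(p^{-1/6}).
\]
The implicit constants may depend on $M$.
\end{lem}
\begin{proof}
If $(t,x)\in\D$ and $n\geq1$, then $\lambda^n|t|\lesssim p^{-1/6}$. We claim that in the region $|t|\lesssim p^{-1/6}$,
\begin{equation}\label{eq:Wapprox}
W(t,r)=\Lw h(t/\lambda^2,r/\lambda^2)+R(t,r),\qquad|R|+r|\partial R|\lesssim p^{-1/6}.
\end{equation}
By \eqref{eq:crude}, the part $G-G^\sharp$ contributes $O(p^{-9})$. For $G^\sharp$, the variable $\eta'$ in \eqref{eq:ret} runs through all of $I$, and $r'\simeq1$. If we replace $\mu$ by $\mu_0:=1-\frac{\xi-\xi'}r$, we obtain exactly $\Lw q[G]$, which is the first term in \eqref{eq:Wapprox}. Since
\[
\mu-\mu_0=\frac{(\xi-\xi')(\xi'-\eta)}{2rr'},
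\]
the kernel $P_{\ell_i}(\mu)-P_{\ell_i}(\mu_0)$ is $O(r)$, has bounded derivatives, and vanishes at $\xi'=\xi$ and at $\xi'=\eta$. The error and its $r\partial$-derivatives are therefore $O(r)$. This proves \eqref{eq:Wapprox}.

For $1\le n\le9$ we have $\lambda^{na}=1+O(p^{-1}\log p)$. Hence $W_n$ equals $\E^n\Lw h(\lambda^{n-2}\,\cdot)$ up to an error of the size in \eqref{eq:Wapprox}. The term $n=2$ gives $\Lw h$.

Consider $n=1$. Admissibility implies $|h(s)|\lesssim e^{\nu\beta s}$, so $|\Lw h|\lesssim\min\{r^{-1},e^{\nu\beta\xi}\}\lesssim|t|^{-1}$. It follows that $\Lw h(\cdot/\lambda)=O(\lambda p^{1/3})$ on $\D$. On $\Bx$ we differentiate the second formula in \eqref{eq:L}, with $h(\xi'/\lambda)$ in place of $h(\xi')$. The upper endpoint contributes $\frac1{2r}h(\xi/\lambda)$ to the $\xi$-derivative. All other terms are $O(\lambda)$.

For $3\le n\le9$ we use that $h$ is Lipschitz and $\int_{-1}^1P_{\ell_i}=0$. This gives $|\Lw h|+r|\partial\Lw h|\lesssim r$, and these terms are $O(\lambda p^{1/3})$. Finally, for $n\geq10$ the Lipschitz bound on $W$ yields $|W_n|+r|\partial W_n|\lesssim p^{4+1/3}\lambda^n$, and the sum of these terms is $O(p^{-2/3})$.
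\end{proof}

\section{Nonlinear theory}
We now let the incoming field hit the wall. Throughout this section $(G,\beta)$ is admissible and $|\theta-\bar\theta|\le1$. We define $\gamma>0$ and $\rho:I\to(0,\infty)$ by
\begin{equation}\label{eq:rho}
\rho(\eta):=\gamma|\phi(0,\eta)|^{p-1},\qquad\int_I\rho(\eta)\,d\eta=8\sigma(h)e^\theta,
\end{equation}
where $\phi$ is written in the coordinates $(\xi,\eta)$. On $\D$ we consider the equation
\begin{equation}\label{eq:volterra}
u=\phi-\Rt(1_{\D_\lambda}\tilde G),\qquad\tilde G:=Vu,\qquad V:=\gamma|u|^{p-1}.
\end{equation}

\subsection{Estimates on the nonlinearity}
The defocusing sign is what makes the following a priori bounds possible.

\begin{lem}\label{lem:apriori}
There are constants $C,c'>0$, independent of $M$, such that the following holds if $p$ is sufficiently large in terms of $M$. Eq.~\eqref{eq:volterra} has a unique Lipschitz solution on $\D$. It is equivariant and satisfies
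\begin{gather}
V\le C\rho(\eta)e^{\nu p\xi},\quad\rho\le Cp,\quad|u-\phi|\le\frac Cp,\quad|u|+|\partial u|\le C\qquad\text{on }\Bx,\label{eq:inbox}\\
V+|\tilde G|\le e^{-c'p}\quad\text{on }\D\setminus\Bx,\qquad\qquad\|\tilde G\|_\Lip\le Cp^2.\label{eq:outbox}
\end{gather}
For fixed $p$, the map $(G,\beta,\theta)\mapsto\tilde G$ is continuous with respect to the supremum norm.
\end{lem}
\begin{proof}
By Lemma \ref{lem:in} and (H3), we have $|\partial\phi|\le C$ and $\partial_\xi\log|\phi|\geq2\nu$ on $\Bx$. Therefore
\begin{equation}\label{eq:freeV}
\gamma|\phi(\xi,\eta)|^{p-1}\le\rho(\eta)e^{\nu p\xi}\qquad\text{on }\Bx.
\end{equation}
Since $|\partial_\eta\log\rho|\le Cp$ and $\int_I\rho\le C$, we also get $\rho\le Cp$. By (H1), $|\phi|\geq1-c$ on $\{0\}\times I'$, so $\gamma\le C(1-c)^{-p}$. Moreover, $|\phi|\le1-3c$ on $\D\setminus\Bx$.

Eq.~\eqref{eq:volterra} is of Volterra type in $t$. By Kirchhoff's formula and the contraction mapping principle it has a unique equivariant Lipschitz solution, which can be continued as long as it stays bounded. Suppose that up to some time
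\begin{equation}\label{eq:boot}
|u-\phi|\le p^{-1/2}\quad\text{on }\D,\qquad|u|\le|\phi|+p^{-1}\quad\text{on }\Bx.
\end{equation}
This is true initially, where $u=\phi$. Then \eqref{eq:freeV} gives $V\le C\rho e^{\nu p\xi}$ on $\Bx$. Outside of $\Bx$ we have $|u|\le1-2c$, so $V$ and $\tilde G$ are exponentially small. Thus $u-\phi$ equals $-\Rt(1_\Bx\tilde G)$ up to an exponentially small error, and \eqref{eq:ret} yields
\[
|\Rt(1_\Bx\tilde G)|\le\frac Cr\int_\eta^\xi e^{\nu p\xi'}d\xi'\le C\min\Big\{\frac1{pr},e^{\nu p\xi}\Big\}\le\frac C{p|t|}.
\]
This is $O(p^{-2/3})$ on $\D$ and $O(p^{-1})$ on $\Bx$. By (H2), both components of $\phi$ and of $u$ are negative on $\Bx$, and the kernel in \eqref{eq:ret} is positive. Hence $\phi\cdot\Rt(1_\Bx\tilde G)\geq0$ on $\Bx$, and we conclude that
\[
|u|^2\le|\phi|^2+Cp^{-2}\qquad\text{on }\Bx.
\]
Both inequalities in \eqref{eq:boot} have been improved. So they hold on all of $\D$, and the solution exists there.

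Next, we apply \eqref{eq:retder} on $\Bx$. The integral along the incoming ray is bounded by $C\int_I\rho$, and the one along the outgoing ray by $C\rho/p$. The remaining terms are $O(p^{-1})$. This gives $|\partial u|\le C$, and therefore $|\nabla_{t,x}\tilde G|\le Cp^2$ on $\Bx$. Outside of $\Bx$, Lemma \ref{lem:ret} implies
\[
|\nabla_{t,x}\tilde G|\le pV|\nabla_{t,x}u|\le Cpe^{-c'p}\big(p^4+p\|\tilde G\|_\Lip\big).
\]
Since $\D$ is convex, we obtain $\|\tilde G\|_\Lip\le Cp^2$.

Finally, each $W_n$ depends continuously on $(G,\beta)$, and the series for $\phi$ converges uniformly. So $\phi$ and $\gamma$ depend continuously on $(G,\beta,\theta)$, and by Gronwall's inequality so does $u$.
\end{proof}

\subsection{The reflection law}
The next result says that the impact produces a kink again, whatever the fine structure of the incoming field may be.

\begin{prop}\label{prop:reflect}
As $p\to\infty$, we have
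\[
\big\|q[\tilde G](\,\cdot\,/p)-\tilde\jf(h)\,\Hs\big(\theta+\sigma(h)\,\cdot\,\big)\big\|_{\Lip((-\infty,0])}\to0,
\]
uniformly with respect to admissible $(G,\beta)$ and $|\theta-\bar\theta|\le1$.
\end{prop}
\begin{proof}
It suffices to prove the convergence along a subsequence of an arbitrary sequence of data with $p\to\infty$. The profiles $h$ are uniformly Lipschitz and decay exponentially at a uniform rate. So we may assume that $\theta$ converges and that $h\to h_\infty$ uniformly. We write $\ff,\sigma,r_\infty$ for $\ff(h_\infty),\sigma(h_\infty),r_{h_\infty}$, and we use the variable $s=p\xi$.

By \eqref{eq:inbox}, both functions in the statement and their derivatives are $O(e^{\nu s})$. It is thus enough to consider $s$ in compact sets.

By Lemma \ref{lem:in}, $|\phi(0,\cdot)|$ converges uniformly on $I$ to $|\Lw h_\infty(0,\cdot)|$, which has the unique maximum point $-2r_\infty$. In view of \eqref{eq:rho}, there are intervals $I_p$ that shrink to this point and satisfy $\int_{I\setminus I_p}\rho\to0$. For bounded $s$ we have $\xi/\lambda\to0$. So for bounded $s$ and $\eta\in I_p$, Lemma \ref{lem:in} and \eqref{eq:sigma} give
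\begin{equation}\label{eq:frozen}
\phi=\ff+o(1),\qquad\partial_\xi\log|\phi|=\sigma+o(1).
\end{equation}

Define
\[
\psi(s,\eta):=\frac14\int_{-\infty}^s\int_{\min I}^\eta(1_\Bx V)(s'/p,\eta')\,d\eta'ds'\geq0.
\]
Because $V\le C\rho e^{\nu s}$, the measure $1_\Bx V\,ds'd\eta'$ has bounded mass and concentrates on the set where $s'$ is bounded and $\eta'\in I_p$. For two points in this set, $\mu\to1$, $r'/r\to1$, and $u\to\ff$. Thus \eqref{eq:ret} implies
\[
p(u-\phi)=-\psi\,\ff+o(1)
\]
for bounded $s$ and $\eta\in I_p$. Together with \eqref{eq:frozen} this yields
\begin{equation}\label{eq:Vlim}
V=\rho(\eta)\big(e^{\sigma s-\psi}+o(1)\big)
\end{equation}
there. Using $V\le C\rho e^{\nu s}$ once more, we find that
\begin{equation}\label{eq:liouville}
\psi(s,\eta)=\frac14\int_{-\infty}^s\int_{\min I}^\eta e^{\sigma s'-\psi(s',\eta')}\rho(\eta')\,d\eta'ds'+o(1),
\end{equation}
uniformly for $s\le0$ and $\eta\in I$.

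Without the error term this is Liouville's equation. It is solved by
\[
\psi_0(s,\eta):=2\log\Big(1+\frac{e^{\sigma s}}{8\sigma}\int_{\min I}^\eta\rho\Big),
\]
as one checks by computing $\partial_s\partial_\eta\psi_0=\frac14\rho e^{\sigma s-\psi_0}$. The map $y\mapsto e^{-y}$ is $1$-Lipschitz on $[0,\infty)$, and $\int_I\rho\le C$. Gronwall's inequality in $s$, applied to $\sup_\eta|\psi-\psi_0|$, therefore shows that $\psi-\psi_0\to0$ uniformly. By \eqref{eq:Vlim},
\begin{equation}\label{eq:impulse}
\int_{\min I}^\eta V\,d\eta'=4\partial_s\psi_0(s,\eta)+o(1).
\end{equation}
The normalization \eqref{eq:rho} gives $4\partial_s\psi_0(s,\max I)=8\sigma\Hs(\theta+\sigma s)+o(1)$, and the same holds after one differentiation in $s$. Consequently,
\[
q[\tilde G](s/p)=-\frac{r_\infty}2\,\ff\int_IV\,d\eta+o(1)=-4r_\infty\sigma\,\ff\,\Hs(\theta+\sigma s)+o(1),
\]
which is the asserted limit.

It remains to treat the derivative. For bounded $s$ and $\eta\in I_p$, we infer from \eqref{eq:retder} and \eqref{eq:impulse} that $\partial_\xi(u-\phi)=-\ff\,\partial_s\psi_0+o(1)$. Hence $\partial_\xi\log|u|=\sigma-\partial_s\psi_0+o(1)$, and
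\[
\partial_s(rVu)=rVu\,\partial_\xi\log|u|+O(V/p)=\rho\,\big(r_\infty\ff\,\partial_se^{\sigma s-\psi_0}+o(1)\big).
\]
For $\eta\in I\setminus I_p$ the left-hand side is $O(\rho)$. Integration over $I$ completes the proof.
\end{proof}

\section{Discrete self-similarity}
We now choose the parameters in such a way that the outgoing source $\tilde G$ equals the incoming source $G$.

\subsection{Variation of the parameters}
Fix a $\chi_1\in C_c^\infty(I)$ with $\int\chi_1=1$. To $\jf\in\R^2$, $\theta\in\R$, and $\beta\in[\bar\beta/2,2\bar\beta]$ we associate the model source
\[
K_{\jf,\theta,\beta}(\xi,\eta):=-\frac2r\,\chi(\xi)\chi_1(\eta)\,\jf\,\Hs(\theta+p\xi/\beta).
\]
For $(\jf,\theta)$ in a bounded set, $K=K_{\jf,\theta,\beta}$ satisfies $\|K\|_\Lip\lesssim p$ and $\int_I|K^\sharp|d\eta\lesssim e^{\nu p\xi}$. Furthermore, $\sup|K-K^\sharp|$ and
\[
\big\|q[K](\cdot/p)-\jf\,\Hs(\theta+\cdot/\beta)\big\|_\Lip
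\]
are exponentially small in $p$.

\begin{prop}\label{prop:fixed}
There is an $M\geq1$ such that for all sufficiently large $p$ there exist an admissible pair $(G,\beta)$ and a $\theta$ with $\tilde G=G$.
\end{prop}
\begin{proof}
The constants in Lemma \ref{lem:apriori} do not depend on $M$. So we can fix $M$ such that, for large $p$, the integrals $\int_I|\tilde G^\sharp|d\eta$ and $\int_I|K^\sharp|d\eta$ are at most $\frac M2e^{\nu p\xi}$ for all sources $\tilde G$ and $K$ that occur below.

For $\eps>0$ let $\mathcal K$ be the set of all equivariant $G^\perp$ on $\D$ with
\begin{gather*}
\|G^\perp\|_\Lip\le p^3,\qquad|G^\perp-(G^\perp)^\sharp|\le p^{-10},\\
\int_I|(G^\perp)^\sharp|d\eta\le Me^{\nu p\xi},\qquad\|q[G^\perp](\cdot/p)\|_\Lip\le\eps.
\end{gather*}
This set contains $0$, is convex, and is compact in the supremum norm. Let $\mathcal Y$ be the closed disk of radius $\delta_1$ around $(\bar\theta,\bar w)$. To a point
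\[
((\theta,w),\beta,G^\perp)\in\mathcal X:=\mathcal Y\times[\bar\beta/2,2\bar\beta]\times\mathcal K
\]
we assign $G:=K_{\jf(w),\theta,\beta}+G^\perp$. Its profile satisfies $\|h-h_{\theta,w}\|_\Lip\le C\eps$ for large $p$. Hence $(G,\beta)$ is admissible if $\delta_1$ and $\eps$ are small. We define a continuous map on $\mathcal X$ by
\begin{align*}
(\theta,w)&\mapsto(\theta,w)-(\mathbf Q')^{-1}\big(\tilde\jf(h)-\jf(w)\big),\\
\beta&\mapsto1/\sigma(h),\\
G^\perp&\mapsto\tilde G-K_{\tilde\jf(h),\theta,1/\sigma(h)},
\end{align*}
and we claim that it takes $\mathcal X$ to itself.

By Lemma \ref{lem:Q} we can fix $\delta_1$ so small that the first component lies in the disk of radius $\delta_1/2$ whenever $h$ is replaced by $h_{\theta,w}$. Since $\tilde\jf$ is continuous and $\mathcal Y$ is compact, we can then fix $\eps$ so small that the first component lies in $\mathcal Y$. The second component belongs to $[\bar\beta/2,2\bar\beta]$ by the choice of $\eps_0$. For large $p$, the third component satisfies the first three conditions of $\mathcal K$ by Lemma \ref{lem:apriori}, and the fourth one by Proposition \ref{prop:reflect}. This proves the claim.

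Schauder's theorem now provides a fixed point. At this point $\tilde\jf(h)=\jf(w)$ and $1/\sigma(h)=\beta$, and therefore $G=K_{\jf(w),\theta,\beta}+G^\perp=\tilde G$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}
Let $(G,\beta,\theta)$ be as in Proposition \ref{prop:fixed}, and define $W_n$ by \eqref{eq:W} for all $n\in\mathbb Z$. We set
\[
u:=\sum_{n\in\mathbb Z}W_n\qquad\text{on }\Gamma.
\]
On a compact subset of $\Gamma$ only finitely many terms with $n<0$ are nonzero, and the terms with $n\geq0$ decay geometrically in the Lipschitz norm. Hence $u$ is locally Lipschitz. By shifting the index we see that $u$ satisfies \eqref{eq:dss}.

On $\D_\lambda$ the terms with $n<0$ vanish. There we have $u=\phi-\Rt(1_{\D_\lambda}G)$ with $G=\tilde G$, so $u$ is the solution of \eqref{eq:volterra}, and $G=\gamma|u|^{p-1}u$. Since $ap=a+2$, the relation \eqref{eq:dss} shows that
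\[
\Box W_n=-\gamma|u|^{p-1}u\,1_{\lambda^{-n}\D_\lambda}
\]
for every $n$. The sets $\lambda^{-n}\D_\lambda$ tile $\Gamma$. Thus $u$ solves Eq.~\eqref{eq:gamma} in the sense of distributions. By (H1), Lemma \ref{lem:in}, and \eqref{eq:inbox}, it does not vanish on $\{0\}\times I'$.

We turn to smoothness. Suppose that, for some $k\geq1$, the norm $\|G(t,\cdot)\|_{H^k(\B^3_{|t|})}$ is bounded on $\D_\lambda$. This is the case for $k=1$. We extend $G$ to $\R^3$ and apply the energy inequality, which bounds $\|W(t,\cdot)\|_{H^{k+1}(\B^3_{|t|})}$ uniformly for $t<0$. By scaling,
\[
\|\nabla^{k+1}W_n(t,\cdot)\|_{L^2(\B^3_{|t|})}\lesssim\lambda^{n(a+k-\frac12)},
\]
and this is summable over $n\geq0$. So $u$ is bounded in $H^{k+1}$ on $\D_\lambda$. Since $p$ is odd and $H^{k+1}$ is an algebra, the same is true for $G$. By induction and \eqref{eq:dss}, all spatial derivatives of $u$ are locally bounded on $\Gamma$. The equation then yields the time derivatives, and $u_*:=\gamma^{1/(p-1)}u$ has the required properties.

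Finally, extend $u_*[-1]$ from the closed unit ball to smooth, compactly supported data on $\R^3$. By finite speed of propagation, a smooth solution on $[-1,0]\times\R^3$ with these data would agree with $u_*$ on $\Gamma\cap\{t\geq-1\}$. This is impossible, because $|u_*(\lambda^nt,\lambda^nx)|=\lambda^{-na}|u_*(t,x)|$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pert}}
\begin{proof}
From now on $p$ is fixed and no symmetry is imposed. If $u$ solves Eq.~\eqref{eq:pert}, then
\[
u_n(t,x):=\lambda^{na}\E^nu(\lambda^nt,\lambda^nx)
\]
solves an equation of the same type with a perturbation $F_n$. A monomial of degree $k$ in $A$ acquires the factor $\lambda^{na(p-k)}$, and one in $B^i$ acquires the factor $\lambda^{n(1-ka)}$. By Assumption \ref{asm:F}, all coefficients of $F_n$ and their derivatives are therefore $O(\lambda^{na})$ on $\Gamma\cap\{t\geq-1\}$.

The space $H^2(\B^3_1)$ is an algebra and acts on $H^1(\B^3_1)$ by multiplication. By the energy inequality in the cone, the Cauchy problem on $\Gamma\cap\{-1\le t\le-\lambda\}$ is thus well posed in $\mathcal H$ near $\mathbf u_*:=u_*[-1]$, for all large $n$. The solution depends smoothly on the data and on the coefficients, and smooth data yield smooth solutions. Hence the maps
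\[
\mathcal P_n:u_n[-1]\mapsto u_{n+1}[-1]
\]
are defined on a fixed neighborhood of $\mathbf u_*$. They satisfy $\mathcal P_n=\mathcal P+O(\lambda^{na})$ in $C^1$, where $\mathcal P$ is the smooth map that belongs to $F=0$. By \eqref{eq:dss}, $\mathcal P(\mathbf u_*)=\mathbf u_*$.

Let $\mathbf L:=\mathcal P'(\mathbf u_*)$, and let $\mathbf S$ be the corresponding operator for the free wave equation. The linearized nonlinearity is a multiplication by a smooth matrix. By Duhamel's formula, $\mathbf L-\mathbf S$ maps $\mathcal H$ boundedly to $H^3\times H^2(\B^3_1)$, so it is compact. The energy inequality for $\nabla u$ shows that $\mathbf S$ contracts the seminorm
\[
\big(\|\nabla^2v_0\|_{L^2}^2+\|\nabla v_1\|_{L^2}^2\big)^{1/2}
\]
by the factor $\lambda^{a+1/2}$. This seminorm has a finite-dimensional kernel and is equivalent to the associated quotient norm. Consequently, the essential spectral radius of $\mathbf L$ is at most $\lambda^{a+1/2}$.

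Choose $\vartheta\in(\lambda^a,1)$ such that $\mathbf L$ has no spectrum on the circle of radius $\vartheta$. Let $\Pi$ be the Riesz projection for the spectrum outside of this circle. It has finite rank, so by density there is a space $\mathcal Z$ of smooth pairs that $\Pi$ maps isomorphically onto its range. For sequences in $\mathcal H$ we use the norm $\|\mathbf y\|_\vartheta:=\sup_{k\geq0}\vartheta^{-k}\|\mathbf y_k\|_{\mathcal H}$. If $\|\mathbf g\|_\vartheta<\infty$, the linear problem
\[
\mathbf y_{k+1}=\mathbf L\mathbf y_k+\mathbf g_k,\qquad\mathbf y_0\in\mathbf v+\mathcal Z,
\]
has a unique solution with finite norm, and $\|\mathbf y\|_\vartheta\lesssim\|\mathbf v\|_{\mathcal H}+\|\mathbf g\|_\vartheta$. Indeed, one must have
\[
\Pi\mathbf y_k=-\sum_{j\geq k}\mathbf L^{k-j-1}\Pi\mathbf g_j.
\]
This determines the element of $\mathcal Z$, and $(1-\Pi)\mathbf y_k$ is then obtained by forward iteration.

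We apply this with
\[
\mathbf g_k=\mathcal P_{n+k}(\mathbf u_*+\mathbf y_k)-\mathbf u_*-\mathbf L\mathbf y_k.
\]
Since $\lambda^a<\vartheta<1$, we have $\|\mathbf g\|_\vartheta\lesssim\|\mathbf y\|_\vartheta^2+\lambda^{na}$. The Lipschitz constant of $\mathbf y\mapsto\mathbf g$ is $O(\|\mathbf y\|_\vartheta+\lambda^{na})$. For small $\eps$ and large $n$, the contraction mapping principle yields a solution with $\|\mathbf y\|_\vartheta\lesssim\eps+\lambda^{na}$ and $\mathbf y_0=\mathbf v+\mathbf z$ for some $\mathbf z\in\mathcal Z$.

Since $n$ is even, $\E^n=1$. The solution of Eq.~\eqref{eq:pert} with the stated data therefore exists on $\Gamma\cap\{t\geq-T\}$, is smooth, and satisfies $u_{n+k}[-1]=\mathbf u_*+\mathbf y_k$ for all $k\geq0$. Undoing the scaling gives the asserted bounds with $\lambda^\omega=\vartheta$. By Sobolev embedding they imply
\[
|t|^a\|u(t,\cdot)-u_*(t,\cdot)\|_{L^\infty(\B^3_{|t|})}\to0\qquad\text{as }t\to0-,
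\]
and so $u$ is unbounded by \eqref{eq:dss}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AP75} L.~Amerio and G.~Prouse. Study of the motion of a string vibrating against an obstacle. \emph{Rend. Mat. (6)}, 8:563--585, 1975.
\bibitem{BC24} T.~Buckmaster and J.~Chen. Blowup for the defocusing septic complex-valued nonlinear wave equation in $\R^{4+1}$. arXiv:2410.15619.
\bibitem{DS16} R.~Donninger and B.~Sch\"orkhuber. On blowup in supercritical wave equations. \emph{Comm. Math. Phys.}, 346:907--943, 2016.
\bibitem{DW20} R.~Donninger and D.~Wallauch. Blowup behavior of strongly perturbed wave equations. arXiv:2006.04600.
\bibitem{Gri90} M.~Grillakis. Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity. \emph{Ann. of Math. (2)}, 132:485--509, 1990.
\bibitem{Jor61} K.~J\"orgens. Das Anfangswertproblem im Gro\ss en f\"ur eine Klasse nichtlinearer Wellengleichungen. \emph{Math. Z.}, 77:295--308, 1961.
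\bibitem{KM11} C.~Kenig and F.~Merle. Nondispersive radial solutions to energy supercritical non-linear wave equations, with applications. \emph{Amer. J. Math.}, 133:1029--1065, 2011.
\bibitem{KV11} R.~Killip and M.~Visan. The defocusing energy-supercritical nonlinear wave equation in three space dimensions. \emph{Trans. Amer. Math. Soc.}, 363:3893--3934, 2011.
\bibitem{Leb05} G.~Lebeau. Perte de r\'egularit\'e pour les \'equations d'ondes sur-critiques. \emph{Bull. Soc. Math. France}, 133:145--157, 2005.
\bibitem{Lio53} J.~Liouville. Sur l'\'equation aux diff\'erences partielles $\frac{d^2\log\lambda}{du\,dv}\pm\frac{\lambda}{2a^2}=0$. \emph{J. Math. Pures Appl.}, 18:71--72, 1853.
\bibitem{MRRS22} F.~Merle, P.~Rapha\"el, I.~Rodnianski, and J.~Szeftel. On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations. \emph{Invent. Math.}, 227:247--413, 2022.
\bibitem{MZ03} F.~Merle and H.~Zaag. Determination of the blow-up rate for the semilinear wave equation. \emph{Amer. J. Math.}, 125:1147--1164, 2003.
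\bibitem{NIST} F.~Olver, D.~Lozier, R.~Boisvert, and C.~Clark, editors. \emph{NIST Handbook of Mathematical Functions}. Cambridge University Press, 2010.
\bibitem{OAI26} OpenAI. Stable self-similar blowup for a supercritical defocusing Schr\"odinger equation on the torus. Preprint, github.com/openai/math, 2026.
\bibitem{Sch80} M.~Schatzman. A hyperbolic problem of second order with unilateral constraints: the vibrating string with a concave obstacle. \emph{J. Math. Anal. Appl.}, 73:138--191, 1980.
\bibitem{SWZ25} F.~Shao, D.~Wei, and Z.~Zhang. On blow-up for the supercritical defocusing nonlinear wave equation. \emph{Forum Math. Pi}, 13, 2025.
\bibitem{SWZ26} F.~Shao, D.~Wei, and Z.~Zhang. On blow-up for the supercritical defocusing nonlinear scalar wave equation. arXiv:2610.19757.
\bibitem{Str88} M.~Struwe. Globally regular solutions to the $u^5$ Klein--Gordon equation. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 15:495--513, 1988.
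\bibitem{Tao07} T.~Tao. Global regularity for a logarithmically supercritical defocusing nonlinear wave equation for spherically symmetric data. \emph{J. Hyperbolic Differ. Equ.}, 4:259--265, 2007.
\bibitem{Tao16} T.~Tao. Finite-time blowup for a supercritical defocusing nonlinear wave system. \emph{Anal. PDE}, 9:1999--2030, 2016.
\end{thebibliography}

\end{document}
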